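# Hedgehogs of Locally Univalent Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a holomorphic map with an irrationally indifferent fixed point $\alpha$. Let $E$ be any compact neighborhood of $\alpha$, in the domain of $f$, that contains no critical point. Then:

- $E$ contains a hedgehog which reaches $\partial E$, although $f$ need not be injective on $E$.
- Of any two hedgehogs of $f$ at $\alpha$, one contains the other.

As a corollary, the mother hedgehog of an arbitrary holomorphic map contains a critical point whenever it is a compact subset of the domain. This answers the question of Childers, in particular for all rational maps. It also follows that $f$ is univalent near the closure of every relatively compact Siegel disk with no critical point on its boundary. Such a boundary has exactly two complementary components and carries no periodic point.

**§1. Introduction.** Let $U\subset\mathbb C$ be open and let $f:U\to\widehat{\mathbb C}$ be holomorphic. Suppose that $f$ fixes $\alpha\in U$ with multiplier $e^{2\pi i\theta}$, where $\theta$ is irrational. In the *Siegel case*, $f$ is conjugate to a rotation near $\alpha$, and the largest disk of linearization is the *Siegel disk* $\Delta$. Otherwise we are in the *Cremer case*. To fit a rational map of degree at least two into this setting, we place one of its critical points at $\infty$ and take $U=\mathbb C$.

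By a *hedgehog* we mean a continuum $K\subset U$ such that:

1. $\alpha\in K$ and $K\ne\{\alpha\}$;
2. $K$ is *full*, that is, $\mathbb C\setminus K$ is connected;
3. $f(K)=K$, and $f$ is univalent in a neighborhood of $K$.

These are the Siegel compacta of Pérez-Marco [PM1]. It is convenient here to count the closed invariant subdisks of $\Delta$ among the hedgehogs. Following Childers [Chi], we call the closure $M$ of the union of all hedgehogs the *mother hedgehog*.

Every hedgehog can be slightly enlarged. An increasing family of hedgehogs may nevertheless have a limit near which $f$ is not univalent, for one of two reasons. The limit may contain a critical point, or it may contain two distinct points with the same image. We will show that the second event never happens without the first.

**§2. Harmonic measure.** Let $K\subset\mathbb C$ be a full continuum with more than one point, and put $\Omega=\widehat{\mathbb C}\setminus K$. Let
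$$\varphi:\{|\zeta|>1\}\cup\{\infty\}\to\Omega$$
be the Riemann map with $\varphi(\infty)=\infty$ and $\varphi'(\infty)>0$. We regard the unit circle as the *ideal boundary* of $\Omega$, and write $\mu_z$ for the harmonic measure on it as seen from $z\in\Omega$. We denote by $d(z)$ the Euclidean distance from $z$ to $K$, and by $B(z,r)$ a Euclidean disk. The hyperbolic metric of $\Omega$, of curvature $-1$, has density $\rho$ and distance $\operatorname{dist}_\Omega$.

We need three standard facts.

- *Koebe estimates.* If $d(z)\le\frac12\operatorname{diam}K$, then $1/(4d(z))\le\rho(z)\le2/d(z)$. So a path of hyperbolic length $L$ from $z$ has Euclidean length at most $(e^{4L}-1)d(z)$, provided $e^{4L}d(z)\le\frac12\operatorname{diam}K$. Conversely, $|w-z|\le\kappa d(z)$ with $\kappa<1$ implies $\operatorname{dist}_\Omega(z,w)\le-2\log(1-\kappa)$.
- *Harnack's inequality.* $\mu_w\le e^{\operatorname{dist}_\Omega(z,w)}\mu_z$. Conversely, if $|\mu_z(A)-\mu_w(A)|\le s\le1/4$ for every arc $A$, then $\operatorname{dist}_\Omega(z,w)\le Cs$.
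- *Short geodesics.* Suppose that $\mu_z(J)\ge1/2$ for an arc $J$ and that $d(z)/\operatorname{diam}K$ is small. Then some geodesic ray from $z$ to an interior point of $J$ has Euclidean length at most $Cd(z)$ [Po, Corollary 4.18].

Here $C$ is absolute. The first and third facts follow from their versions for plane domains by applying $z\mapsto1/(z-p)$, where $p\in K$ is far from the point of $K$ nearest to $z$.

**§3. Closest returns.** No arithmetical condition will be placed on $\theta$. Let $q_n$ be the denominators of its continued fraction, and let $\beta_n=\|q_n\theta\|$ be the distance from $q_n\theta$ to $\mathbb Z$. The points $j\theta$ with $0\le j<q_{n+1}$ cut $\mathbb T=\mathbb R/\mathbb Z$ into arcs of lengths $\beta_n$ and $\beta_n+\beta_{n+1}$. Consequently:

- If $J$ is an arc of length at most $k\beta_n$, the arcs $J-j\theta$ with $0\le j<q_{n+1}$ cover each point at most $k+1$ times.
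- If $I$ and $I^*$ have lengths $\beta_n$ and $3\beta_n$, then $I\subset I^*-j\theta$ for some $0\le j<q_{n+1}$.

**§4. Basic results.** The following theorem is the only result on hedgehogs that our proofs use.

**Theorem 1** (Pérez-Marco [PM1]).

(a) *Let $D\ni\alpha$ be a Jordan domain with smooth boundary. If $f$ and its local inverse at $\alpha$ are univalent near $\overline D$, then some hedgehog in $\overline D$ meets $\partial D$.*

(b) *For every hedgehog $K$, the map $g=\varphi^{-1}\circ f\circ\varphi$ extends by reflection to an analytic diffeomorphism of the unit circle with rotation number $\theta$.*

Previous results which go beyond a domain of univalence depend on global properties of the map. The closest ones are these.

**Theorem 2.**

(a) *The mother hedgehog of a quadratic Cremer polynomial contains the critical point* [Chi].

(b) *For quadratic polynomials* [DL], *and for polynomials of Zakeri type* [DLZ], *there is a full invariant continuum through $\alpha$ which contains a critical point and on which $f$ is a homeomorphism.*

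(c) *Let $f$ be entire, with a bounded set of singular values contained in the Julia set. If $\partial\Delta$ contains no singular value, then $f$ is a homeomorphism of $\partial\Delta$* [R].

(d) *Let $f$ be entire, with no wandering domains and with the separation property of* [BF]. *If $\Delta$ is bounded and its filled closure contains no singular value, then $\overline\Delta$ is full* [BF].

Injectivity on $\partial\Delta$ already appears as a hypothesis in the work of Herman [H]. Rempe [R] points out that it is unknown whether this hypothesis can fail. Chéritat and Roesch [CR] point out that it is unknown whether the boundary of a relatively compact Siegel disk can have more than two complementary components.

The title of [Chi] asks the following, which we pose for arbitrary maps.

**Question.** *If $M$ is a compact subset of $U$, must it contain a critical point?*

**§5. Hedgehogs.** Let $K$ be a hedgehog, and let $G$ be the inverse of $f$ near $K$. By Theorem 1(b) and Denjoy's theorem, we can parametrize the ideal boundary by $\mathbb T$ so that $G$ acts on it as $s\mapsto s-\theta$. The *length* $|J|$ of an arc always refers to this parameter.

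Our starting point is the way Zakeri [Z] uses this circle map, following Pérez-Marco. The iterates of the region behind a single crosscut cover a whole collar of $K$, so information at one place spreads all around the hedgehog. In [Z] the required domain of univalence is supplied by a pair of external rays. Here no such domain is given, and we will use the collar to produce one.

**Lemma 1.** *Suppose hedgehogs $K_i$ converge to a hedgehog $K$ in the Hausdorff metric. Then $\varphi_i\to\varphi$ locally uniformly, and $g_i\to g$ uniformly near the unit circle.*

*Proof.* Since $K$ is full, the first claim is Carathéodory's kernel theorem. Let $V$ be a neighborhood of $K$ on which $f$ is univalent and bounded. There is $s>1$ such that $\varphi_i(\{1<|\zeta|<s\})\subset V$ for all large $i$. Since $f$ maps $V\setminus K_i$ into the complement of $K_i$, we have $1<|g_i|\le R$ on this annulus, with $R$ independent of $i$. The reflected maps are therefore uniformly bounded on $\{1/s<|\zeta|<s\}$, and Vitali's theorem applies. $\square$

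Several ingredients below have well-known ancestors. The use of a shortest dynamical interval comes from the theory of circle maps [Y], and control of inverse branches up to summable errors appears in [dFdM]. Finiteness of area is exploited, from inside the Siegel disk, in [GS]. Almost invariant curves around a hedgehog, and the conclusion $f^{q_n}\to\mathrm{id}$ on it, are due to Pérez-Marco [PM2]. What is new is that our estimates do not depend on the neighborhood in which $f$ is univalent.

**§6. Wakes.** Fix a compact set $E\subset U$ without critical points, and a hedgehog $K_0\subset E$. In §§6–7, $K$ is any hedgehog with $K_0\subset K\subset E$. All constants may depend on $f$, $E$, $K_0$ and the parameters named, but **never on $K$ or $n$**.

By compactness there is $\varepsilon>0$ such that, for every $a\in K$, the germ of $G$ at $a$ extends to a branch $G_a$ of $f^{-1}$ on $B(a,\varepsilon)$. We take $\varepsilon$ very small compared with $1$ and with $\operatorname{diam}K_0$.

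**Definition.** For a proper arc $J\subset\mathbb T$ and $0<t<1$, put
$$P_t(J)=\{z\in\Omega:\mu_z(J)>t\}.$$
The *wake* of $J$ is the hyperbolic half-plane $W(J)=P_{1/2}(J)$. Its *thickness* is $\tau(J)=\sup_{W(J)}d$.

An arc of length $\beta=\beta_n$ is a *step* of level $n$. We set
$$Q(z)=\max_{|I|=\beta}\mu_z(I),\qquad \Theta_n(K)=\sup_{|I|=\beta}\tau(I).$$

The quantity $\Theta_n(K)$ is non-increasing in $n$ and tends to $0$ for each fixed $K$. The endpoints of a step have the form $x$ and $g^{q_n}(x)$. So in the situation of Lemma 1 the steps and their wakes converge, and
$$\Theta_n(K_i)\to\Theta_n(K).\tag{1}$$

A point with $\mu_z(J)=y\le1/2$ lies within hyperbolic distance $\log(1/y)$ of $W(J)$. By Koebe,
$$d(z)\le\mu_z(J)^{-4}\,\tau(J)\tag{2}$$
whenever the right side is at most $\frac12\operatorname{diam}K_0$. The same bound holds for the Euclidean length of the shortest geodesic segment from $z$ to $W(J)$. In particular, when $\Theta_n(K)$ is small,
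$$|J|\le k\beta\quad\Longrightarrow\quad\tau(J)\le(2k)^4\,\Theta_n(K).\tag{3}$$

We say that $G$ *continues from $J$* to a domain $V$, with $W(J)\subset V\subset\Omega$, if some holomorphic map $V\to U$ agrees with $G$ at the points of $W(J)$ close to $J$. The continuation is unique and is a branch of $f^{-1}$. It takes values in $\Omega$ because $f(K)=K$. We use the same language for the iterates $G^j$.

**Lemma 2.** *If $\tau(J)$ is small enough, then $G$ continues from $J$ to $W(J)$. Moreover, at every point $z\in\Omega$ of the closure of $W(J)$, the resulting germ extends to $B(z,\varepsilon/2)$.*

*Proof.* Identify $\Omega$ with the upper half-plane so that $W(J)$ is the unit half-disk. For $0<s\le1$, the concentric half-disk $W_s$ of radius $s$ is the wake of a subarc $J_s$. When $s$ is small, $G$ is already defined on $W_s$.

Suppose $G$ continues to $W_s$, and let $z\in\Omega$ lie in the closure of $W_s$. There is a geodesic ray from $z$ to an interior point of $J_s$ of length at most $C\tau(J)<\varepsilon/2$. Except possibly for $z$, this ray lies in $W_s$. It lands at some $a\in K$. The continuation agrees with $G_a$ near the end of the ray, and hence along the whole ray. Thus $G_a$ extends it to $B(z,\varepsilon/2)$.

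So the continuation extends across every point of the semicircle bounding $W_s$. Near the two endpoints it is extended by $G$ itself. By compactness it extends to a larger half-disk. The set of admissible $s$ is therefore open and closed in $(0,1]$. $\square$

If $G$ mapped all of $\Omega$ into itself, Lindelöf's principle would give $\mu_{G(z)}(J-\theta)\ge\mu_z(J)$. The next lemma measures the failure of this inequality by
$$m(J)=\int_{\{0<d<1\}}\mu_z(J)\,d\,\mathrm{area}(z).$$
This is a measure on $\mathbb T$ whose total mass is bounded in terms of $E$.

**Lemma 3.** *Let $0<t<1/2$. If $\tau(J)$ is small enough in terms of $t$, then $G$ continues from $J$ to $P_t(J)$, and there*
$$\mu_{G(z)}(J-\theta)\ \ge\ \mu_z(J)-Ct^{-1}\tau(J)^{1/4}\,m(J).$$

*Proof.* Let $\phi$ map the strip $\Sigma=\{x+iy:0<y<1\}$ conformally onto $\Omega$, with the top line corresponding to $J$. Then $\mu_{\phi(x+iy)}(J)=y$. Put $y_0=(8\tau(J)/\varepsilon)^{1/4}$. We may assume $y_0<\min(t,1/4)$.

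Follow the vertical line downward from $x+i/2$. Let $h(x)$ be the height at which its image under $\phi$ attains Euclidean length $\varepsilon/4$, and put $h(x)=0$ if this never happens. By Lemma 2, the germ of $G$ at $\phi(x+i/2)$ extends to a disk containing this path. Hence $G$ continues to the image of the domain
$$\Sigma'=\{x+iy\in\Sigma:y>h(x)\}.$$
By the length estimate following (2), the part of the path above height $y_0$ has length at most $\varepsilon/8$. So $h<y_0$, and in particular $G$ continues to $P_t(J)$.

Apply Vitali's covering lemma to the intervals $(x-h(x),x+h(x))$ with $h(x)>0$. We obtain disjoint intervals with centers $x_i$ and radii $h_i=h(x_i)$, such that every $x$ with $h(x)>0$ satisfies
$$|x-x_i|\le3h_i\quad\text{and}\quad h(x)\le2h_i\quad\text{for some }i.$$
By the Cauchy–Schwarz inequality,
$$\frac{\varepsilon^2}{64}\le\Big(\int_{h_i}^{y_0}|\phi'(x_i+iy)|\,dy\Big)^2\le\frac1{h_i}\int_{h_i}^{y_0}|\phi'(x_i+iy)|^2y^2\,dy.$$

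The rectangles $R_i=\{|x-x_i|<h_i,\ h_i<y<y_0\}$ are disjoint. Their horizontal segments have bounded hyperbolic length. By Koebe, $|\phi'|$ varies by a bounded factor on each such segment, and $\phi(R_i)\subset\{d<1\}$. Therefore
$$\sum_ih_i^2\le C\sum_i\iint_{R_i}y^2|\phi'|^2\le Cy_0\,m(J).\tag{4}$$

Let $\omega_i$ be the harmonic measure in $\Sigma$ of the interval $(x_i-4h_i,x_i+4h_i)$ of the bottom line. Put $w=\sum h_i\omega_i$. At each point of $\Sigma\setminus\Sigma'$ there is an $i$ with $y\le2h_i$ and $\omega_i\ge c$, where $c>0$ is absolute. So $y\le(2/c)w$ on $\Sigma\setminus\Sigma'$.

Now consider the harmonic function
$$\mu_{G(\phi(x+iy))}(J-\theta)-y+(2/c)\,w$$
on $\Sigma'$. It is bounded below. Its lower limit is nonnegative at every finite boundary point of $\Sigma'$; on the top line this holds because $G$ carries $J$ to $J-\theta$. The two ends of the strip are negligible in the maximum principle, so the function is nonnegative.

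Finally, $\omega_i\le Ch_i/t$ when $y>t$. Hence $w\le Ct^{-1}\sum h_i^2$ there, and (4) completes the proof. $\square$

**Lemma 4.** *Given $k\ge1$ and $0<\eta<1/2$, there is $\delta>0$ with the following property. Suppose $\Theta_n(K)\le\delta$ and $|J|\le k\beta<1$. Then for $0\le j\le q_{n+1}$, the map $G^j$ continues from $J$ to $P_\eta(J)$, and there*
$$\mu_{G^j(z)}(J-j\theta)\ge\mu_z(J)-\eta/2.$$

*Proof.* Apply Lemma 3 with $t=\eta/2$ to the arcs $J,J-\theta,J-2\theta,\dots$ in turn. By (3) and §3, the sum of all the losses is at most
$$C\eta^{-1}\cdot2k\,\delta^{1/4}\cdot(k+1)\,m(\mathbb T).$$
For small $\delta$ this is at most $\eta/2$. By induction, the $i$-th image of $z$ then lies in $P_{\eta/2}(J-i\theta)$, where the next branch is defined. $\square$

If $J'\subset J$, then $P_\eta(J')$ is a connected subset of $P_\eta(J)$. So the continuations from $J'$ and from $J$ agree on it.

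For a step $I$, let $I^k$ be the arc obtained by adding $k$ steps on each side of $I$.

**Lemma 5.** *Given $t,\eta>0$, there are $k$, $\delta$ and $n_1$ such that the following holds for every step $I$ and every $z\in\Omega$, whenever $n\ge n_1$ and $\Theta_n(K)\le\delta$.*

(a) *If $\mu_z(I)\ge t$, then $\mu_z(I^k)\ge1-\eta$.*

(b) *If $\mu_z(I^k)\le1/2$, then each component of $I^k\setminus I$ has $\mu_z$-measure at least $\mu_z(I)$.*

*Proof.* Put $\kappa=\min(t/8,\eta/4,1/20)$. Identify $\Omega$ with the unit disk. Among the arcs of length $3\beta$, let $I^*$ be one whose normalized Euclidean length $\ell$ is least. Let $L^*$ and $R^*$ be the two adjacent arcs of length $3p\beta$, where $p$ is a large integer. Each has normalized Euclidean length at least $p\ell$.

Consider the point $w^*$ at distance $\sqrt p\,\ell$ from the circle, on the radius through the midpoint of $I^*$. It sees each of $L^*,R^*$ with harmonic measure at least $1/2-O(p^{-1/2})$. Fix $p$ so that this exceeds $1/2-\kappa/2$, and put $k=3p+2$.

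Given $I$, choose $0\le j<q_{n+1}$ with $I\subset I^*-j\theta$. Let $w=G^j(w^*)$, using the continuation from $L^*\cup I^*\cup R^*$. The two components $L,R$ of $I^k\setminus I$ contain $L^*-j\theta$ and $R^*-j\theta$. By Lemma 4, with $\kappa$ in place of $\eta$,
$$\mu_w(L)\ge\tfrac12-\kappa,\qquad\mu_w(R)\ge\tfrac12-\kappa.$$

Now normalize the disk so that $w=0$. The arcs $I$ and $Z=\mathbb T\setminus I^k$ have normalized Euclidean length at most $2\kappa$, and they are at least $3/2$ apart. The Poisson kernel satisfies
$$\frac{1-|z|^2}{|z-x|^2}\le\frac2{|z-x|}.$$

(a) If $\mu_z(I)\ge t$, then $z$ is within $4\kappa/t\le1/2$ of $I$. Its distance from $Z$ is at least $1$, so $\mu_z(Z)\le4\kappa\le\eta$.

(b) If $\mu_z(Z)\ge1/2$, the same reasoning puts $z$ at distance at least $1$ from $I$. Hence $\mu_z(I)\le2\kappa(1-|z|^2)$. On the other hand, $\mu_z(L)$ and $\mu_z(R)$ are at least $\frac14(\frac12-\kappa)(1-|z|^2)$, which is larger. $\square$

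**§7. Return maps.** Let $t>0$ be a small absolute constant, specified after Lemma 6. Put $\eta=t/30$, and let $k$ be given by Lemma 5 for the pair $(t/3,\eta)$. Define the *collar*
$$N=\{z\in\Omega:Q(z)>t/3\}.$$
Since $Q\to1$ at the ideal boundary, $K\cup N$ is open.

We fix $\delta$ so small, and $n_1$ so large, that Lemma 5 applies and that Lemma 4 applies to arcs of length $(4k+2)\beta$. We also require $(4k+2)\beta_{n_1}<1/2$. Throughout this section we assume $n\ge n_1$ and $\Theta_n(K)\le\delta$.

**Lemma 6.** *For $0\le j\le q_{n+1}$, the map $G^j$ extends holomorphically to $K\cup N$, and the extensions are uniformly bounded. For every $z\in N$ and every arc $A$,*
$$|\mu_{G^j(z)}(A-j\theta)-\mu_z(A)|\le3\eta.\tag{5}$$

*Proof.* Given $z\in N$, choose a step $I$ with $\mu_z(I)>t/3$, and put $J=I^k$. Then $\mu_z(J)\ge1-\eta$. Define $G^j(z)$ by continuation from $J$.

Any other admissible step $I'$ meets $J$, since $t/3>\eta$. The two continuations are then restrictions of the continuation from the arc $J\cup(I')^k$, so they agree at $z$. This gives a holomorphic map on $N$ which agrees with $G^j$ near $K$. It is uniformly bounded by (3), because $G^j(z)\in W(J-j\theta)$.

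The set $A\cap J$ consists of at most two arcs. Each of them, say $A'$, satisfies
$$\mu_{G^j(z)}(A'-j\theta)\ge\mu_z(A')-\eta.$$
This is trivial if $\mu_z(A')\le\eta$, and otherwise follows from Lemma 4. Hence $\mu_{G^j(z)}(A-j\theta)\ge\mu_z(A)-3\eta$. Applying this to the complementary arc gives (5). $\square$

Suppose that $Q(z)=t$, that $j\le q_{n+1}$, and that $\|j\theta\|\le2\beta$. A shift by at most $2\beta$ changes the $\mu_z$-measure of an arc by at most $2t$. So (5) gives $|\mu_{G^j(z)}(A)-\mu_z(A)|\le3t$ for all arcs $A$. By §2 we may choose the absolute constant $t$ so that
$$\operatorname{dist}_\Omega(z,G^j(z))<1\quad\text{and}\quad|G^j(z)-z|\le d(z)/90.\tag{6}$$
For such $z$, Harnack's inequality also shows that the hyperbolic ball of radius $1$ about $z$ lies in $N$. This ball contains $B(z,d(z)/3)$.

The next proposition converts these estimates, which concern only the outside of $K$, into control on a round disk that overlaps $K$.

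**Proposition 1.** *Let $T=G^{q_n}$.*

(a) *$|T(z)-z|\le C\,\Theta_n(K)$ for all $z\in K$.*

(b) *If $Q(z)\ge1/2$, then $|T(z)-z|>d(z)/10$ and $B(z,3d(z))\subset K\cup N$.*

*Proof.* By (2), the open set $D=K\cup\{Q>t\}$ is bounded. On its boundary $Q=t$ and $d\le t^{-4}\Theta_n(K)$. Thus (a) follows from (6) and the maximum principle.

Let $a\in\mathbb C\setminus(K\cup N)$. On $\partial D$ we have $|z-a|\ge d(z)/3$. By (6) and the maximum principle for $(T(z)-z)/(z-a)$,
$$|T(z)-z|\le|z-a|/30\qquad(z\in D).\tag{7}$$

Now let $\mu_z(I)\ge1/2$ for a step $I=[s,s+\beta]$. Since $q_n\theta\equiv\pm\beta$, we can choose $A$ so that $A$ and $A+q_n\theta$ are, in some order, the arcs
$$[s,\,s+\tfrac12]\quad\text{and}\quad[s+\beta,\,s+\beta+\tfrac12].$$
Their $\mu_z$-measures differ by $\mu_z(I)-\mu_z(I+\frac12)$. This is at least $\frac12-\eta$, because $I+\frac12$ is disjoint from $I^k$. By (5),
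$$|\mu_{T(z)}(A)-\mu_z(A)|\ge\tfrac12-4\eta>\tfrac14.$$
Harnack's inequality gives $\operatorname{dist}_\Omega(z,T(z))>\log\frac54>2\log\frac{10}9$. Hence $|T(z)-z|>d(z)/10$. Now (7) shows that $|z-a|>3d(z)$ for every $a\notin K\cup N$. $\square$

Pérez-Marco's theory shows that hedgehogs in a common domain of univalence are nested. We need this without a common domain, so we include a proof by his method of almost invariant curves.

**Proposition 2.** *Any two hedgehogs $K$ and $K'$ are nested.*

*Proof.* If $\partial K\subset K'$, then $K\subset K'$ because $K'$ is full. So assume that a disk $B$ centered on $\partial K$ is disjoint from $K'$. We will show that $K'\subset K$. We use the preceding results with $E=K_0=K$; they apply for all large $n$.

Choose $w_0\in\Omega$ very close to the center of $B$. For large $n$ we have $Q(w_0)<t$. On the segment from $w_0$ to a nearest point of $K$ there is then a point $w$ with $Q(w)=t$. By Koebe, the hyperbolic ball $H\subset N$ of radius $1$ about $w$ lies in $B$. Let $I$ be a step with $\mu_w(I)=t$.

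Let $j<j'$ index two neighbors in the cyclic order of the points $-j\theta$, $0\le j<q_{n+1}$. By (6), the geodesic segment from $w$ to $G^{j'-j}(w)$ lies in $H$. By (5), $G^{j'-j}$ maps $\{Q>t/2\}$ into $N$. The identity theorem, applied on each $P_{t/2}(I')$ with $I'$ a step, gives $G^j\circ G^{j'-j}=G^{j'}$ on $\{Q>t/2\}$. So the image of our segment under $G^j$ joins $G^j(w)$ to $G^{j'}(w)$.

These images fit together into a closed curve $\Gamma_n\subset\Omega$. The curve is disjoint from $K'$, because $f^j\circ G^j=\mathrm{id}$, $f(K')=K'$ and $H\cap K'=\emptyset$.

The piece of $\Gamma_n$ just described lies in $W(I^k-j\theta)$. As $n\to\infty$, these wakes become uniformly small in the coordinate $\varphi^{-1}$. So $\varphi^{-1}(\Gamma_n)$ tends to the unit circle and winds once around it. Thus $\Gamma_n$ separates $K$ from any given point of $\Omega$ once $n$ is large. Since $K'$ is connected and contains $\alpha$, we conclude that $K'\subset K$. $\square$

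**§8. The main theorem.** We can now remove the univalence hypothesis from Theorem 1(a).

**Theorem 3.** *Let $f:U\to\widehat{\mathbb C}$ be holomorphic, with an irrationally indifferent fixed point $\alpha$. Let $E\subset U$ be a compact set which contains $\alpha$ in its interior and contains no critical point of $f$. Then there is a hedgehog $K\subset E$ with $K\cap\partial E\ne\emptyset$.*

Nothing is assumed about the topology of $E$ or the valence of $f$ on $E$. The Siegel and Cremer cases require no separate treatment.

By Theorem 1(a), there is a hedgehog $K_0$ in the interior of $E$. Let $\mathcal K$ be the family of all hedgehogs $K$ with $K_0\subset K\subset E$. It is totally ordered by Proposition 2. Let $k$, $\delta$ and $n_1$ be as in §7.

The proof of Theorem 3 rests on two lemmas. The first says that at deep levels the thickness cannot take intermediate values.

**Lemma 7.** *Let $0<\delta'\le\delta$. If $n$ is large enough, no $K\in\mathcal K$ satisfies $\delta'\le\Theta_n(K)\le\delta$.*

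*Proof.* Suppose there are $K_i\in\mathcal K$ and $n_i\to\infty$ with $\delta'\le\Theta_{n_i}(K_i)\le\delta$. Choose $z_i$ in the wake of a step of level $n_i$ for $K_i$, at a distance $d_i\in[\delta'/2,\delta]$ from $K_i$. Passing to a subsequence, we may assume that $z_i\to z$, that $d_i\to d>0$, and that the sequence $K_i$ is monotone.

By Proposition 1(b), for large $i$ the return maps $T_i$ are holomorphic and uniformly bounded on $B=B(z,2d)$, and
$$|T_i(z_i)-z_i|>\delta'/20.\tag{8}$$

There is a hedgehog $L\in\mathcal K$ which meets $B$ and is contained in $K_i$ for all large $i$. If the sequence increases, take one of its late terms. If it decreases, take its intersection.

On $L$ we have $T_i=(f|_L)^{-q_{n_i}}$. Since $\Theta_{n_i}(L)\to0$, Proposition 1(a) applied to $L$ shows that $T_i\to\mathrm{id}$ on $L$. The set $L\cap B$ has an accumulation point in $B$. By Vitali's theorem, $T_i\to\mathrm{id}$ locally uniformly on $B$. This contradicts (8). $\square$

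**Lemma 8.** *Let $\mathcal F\subset\mathcal K$ be nonempty. Suppose that, for some $n\ge n_1$, we have $\Theta_n(K)\le\delta$ for all $K\in\mathcal F$. Then the closure $X$ of the union of $\mathcal F$ belongs to $\mathcal K$.*

*Proof.* By monotonicity in the level and Lemma 7, $\sup_{K\in\mathcal F}\Theta_l(K)\to0$ as $l\to\infty$. Let $\delta'>0$ be small. Choose a level $l\ge n$ at which every arc of length at most $(2k+1)\beta$, with $\beta=\beta_l$, has thickness at most $\delta'$ for all $K\in\mathcal F$.

Fix $K\in\mathcal F$. Since $\infty$ lies in none of these wakes, Lemma 5(b) applies with $z=\infty$. So for every step $I$, one of the next $k$ steps to its right has $\mu_\infty$-measure at least $\mu_\infty(I)/k$. The average measure of a step is $\beta$. Start from a step of measure at least $\beta$ and repeat this choice $\lceil1/\beta\rceil$ times, which takes us around the whole circle. It follows that every arc of length $(k+1)\beta$ has measure at least
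$$c=\beta\,k^{-\lceil1/\beta\rceil}.$$

The arcs of measure $c/2$ therefore have thickness at most $\delta'$. Their wakes cover an annulus
$$V_K=\varphi_K(\{1<|\zeta|<s\}),$$
where $s>1$ **does not depend on $K$**. By Lemma 2, $G$ continues to each of these wakes. Two of the wakes intersect only if their arcs overlap. The intersection is then convex and contains the wake of the common arc, so the two continuations agree on it. Thus $G$ extends to a branch of $f^{-1}$ on the open set $K\cup V_K$. Every point of this set lies within $\delta'$ of $K$.

Choose an increasing sequence $K_i\in\mathcal F$ whose union is dense in $X$. Let $\Omega_X$ be the component of $\widehat{\mathbb C}\setminus X$ containing $\infty$. By the kernel theorem, $\varphi_{K_i}$ converges to the Riemann map of $\Omega_X$. For large $i$ we therefore have $\varphi_{K_i}(\{|\zeta|\ge s\})\subset\Omega_X$, that is,
$$\widehat{\mathbb C}\setminus\Omega_X\subset K_i\cup V_{K_i}.\tag{9}$$
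In particular, every point outside $\Omega_X$ is within $\delta'$ of $X$. Since $\delta'$ is arbitrary, $X$ is full.

Fix one such $i$. By (9), we have a branch $G$ of $f^{-1}$ on a neighborhood of $X$, and such a branch is automatically injective. For $i'\ge i$, the maps $G$ and $(f|_{K_{i'}})^{-1}$ agree at $\alpha$. Their coincidence set is closed in $K_{i'}$. It is also open, because $f$ is locally injective on $K_{i'}$. Hence $G(K_{i'})=K_{i'}$, and by compactness $G(X)=X$.

So $f(X)=X$, and $f$ is univalent on the image of $G$, which is a neighborhood of $X$. $\square$

*Proof of Theorem 3.* Choose $n\ge n_1$ so large that $\Theta_n(K_0)<\delta/2$ and that the conclusion of Lemma 7 holds with $\delta'=\delta/2$. Let
$$\mathcal F=\{K\in\mathcal K:\Theta_n(K)<\delta/2\}.$$
By Lemma 8, the closure $X$ of the union of $\mathcal F$ is a hedgehog in $E$. By (1), $\Theta_n(X)\le\delta/2$. Lemma 7 excludes equality, so $\Theta_n(X)<\delta/2$.

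Suppose that $X$ does not meet $\partial E$. Apply Theorem 1(a) to the Jordan domain bounded by $\varphi_X(\{|\zeta|=r\})$, with $r>1$ close to $1$. We obtain a hedgehog $X_r\subset E$ which is not contained in $X$. By Proposition 2 it contains $X$, and so $X_r\to X$ as $r\to1$. By (1), $X_r\in\mathcal F$ when $r$ is close to $1$. This contradicts the definition of $X$. $\square$

The question of §4 now has an affirmative answer.

**Corollary 1.** *If the mother hedgehog $M$ is a compact subset of $U$, it contains a critical point of $f$. In particular:*

(a) *For a rational map of degree at least two, the closure in $\widehat{\mathbb C}$ of the union of the hedgehogs at any irrationally indifferent fixed point contains a critical point.*

(b) *For an entire function, $M$ is unbounded or contains a critical point.*

*Proof.* Otherwise $M$ has a compact neighborhood $E\subset U$ without critical points. Theorem 3 gives a hedgehog which meets $\partial E$ and so is not contained in $M$, which is absurd. For (a), recall that $\infty$ was chosen to be a critical point. $\square$

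**Corollary 2.** *Suppose that $\overline\Delta$ is a compact subset of $U$ and that $\partial\Delta$ contains no critical point. Then, for every rotation number:*

(a) *$f$ is univalent in a neighborhood of $\overline\Delta$.*

(b) *$\partial\Delta$ has exactly two complementary components.*

(c) *$f^{q_n}\to\mathrm{id}$ uniformly on $\overline\Delta$.*

(d) *There is no periodic point on $\partial\Delta$.*

*Proof.* Let $E$ be a small closed neighborhood of $\overline\Delta$, and let $K$ be given by Theorem 3. Since $K$ joins $\alpha$ to $\partial E$, it meets every invariant circle in $\Delta$. Orbits are dense in these circles, so $\overline\Delta\subset K$. This proves (a).

Because $K$ is full, the bounded components of $\mathbb C\setminus\overline\Delta$ lie in $K$, hence in $E$. As $E$ is arbitrarily small, there are none. This proves (b). Thus $\overline\Delta$ is a hedgehog, and (c) follows from Proposition 1(a).

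For (d), let $K_i$ be closed invariant subdisks which exhaust $\Delta$, and apply Lemma 1 to $K_i\to\overline\Delta$. A periodic orbit on $\partial\Delta$ is carried by $\varphi_i^{-1}$ to a periodic orbit of $g_i$ of the same period. These orbits tend to the unit circle. In the limit $g$ has a periodic point on the circle, which is impossible since $\theta$ is irrational. $\square$

Corollary 2 cannot be strengthened to say that $\partial\Delta$ is a Jordan curve: Chéritat [Che] constructed univalent maps for which it is a pseudo-circle.

We have not proved that $f$ remains injective on $M$, or on $\partial\Delta$, once that set contains a critical point. For $M$ this is part of the stronger conjecture formulated in [DLZ], which holds in the cases of Theorem 2(b).
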